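\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathbf X}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The holonomy inverse problem]{Generic injectivity and non-injectivity of the holonomy inverse problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a unitary connection over a closed manifold with Anosov geodesic flow can be recovered from the traces of its holonomies along closed geodesics. A pseudolinearization identity leads to a weighted ray transform acting on the variations of two connections at once. In every dimension $n\geq3$ we prove that a generic connection is determined up to gauge among all unitary connections on all Hermitian bundles, and that the exceptions have infinite codimension. Exceptions do occur: every Riemannian manifold of dimension $n\geq 3$ carries inequivalent connections of rank $n+1$ with the same data. This answers the question of injectivity in odd dimensions in the negative. If the length spectrum is simple, a generic connection is determined by the spectrum of its Laplacian, up to gauge and complex conjugation.
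\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$ whose geodesic flow is Anosov, for instance a manifold of negative curvature. Let $E\to M$ be a Hermitian vector bundle of rank $r$ with a unitary connection $A$. All these objects are smooth. Parallel transport along a curve $\gamma$ is given, in a local frame, by
\[
\dot U+A_\gamma(\dot\gamma)U=0,\qquad U(0)=\mathrm{id}.
\]
For a closed curve this produces the holonomy $\Hol_A(\gamma)$. The \emph{Wilson loops} of $A$ are the numbers
\[
W_A(\gamma)=\tr\Hol_A(\gamma),
\]
where $\gamma$ runs over the primitive oriented closed geodesics. The \emph{holonomy inverse problem} asks whether $W_A$ determines $A$.

There is an obvious gauge. A unitary connection $B$ on a Hermitian bundle $E'$ is \emph{equivalent} to $A$ if some unitary bundle isomorphism $E\to E'$ over the identity carries $A$ to $B$. In that case $W_A=W_B$. We call $A$ \emph{rigid} if every unitary connection $B$, on any Hermitian bundle over $M$, with $W_B=W_A$ is equivalent to $A$.

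We allow $A$ to have a prescribed structure group. Let $G\subset U(r)$ be a closed connected subgroup for which $\C^r$ is a sum of pairwise inequivalent irreducible representations. Examples are $U(r)$, $SU(r)$ and $SO(r)$. Let $P\to M$ be a principal $G$-bundle and $E=P\times_G\C^r$, so that $\ad P\subset\End E$. The connections on $P$ form an affine Fr\'echet space $\A$ modelled on $\Omega^1(\ad P)$, and we regard them as connections on $E$. When $G=U(r)$, $\A$ consists of all unitary connections on $E$.

\begin{thm}\label{main}
Let $(M,g)$ be an Anosov manifold of dimension $n\geq 3$.\\
(1) The rigid connections form a residual subset of $\A$.\\
(2) For every $m\geq0$, the families all of whose members are rigid form a residual subset of $C^\infty([0,1]^m,\A)$.
\end{thm}

Part (2) is what we mean by saying that the exceptions have infinite codimension. Only $A$ is generic in Theorem \ref{main}. The second connection need not be close to $A$, need not satisfy any a priori bound, and need not have structure group $G$.

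The problem for line bundles, and the problem of describing connections with trivial holonomy along all closed geodesics, were studied by Paternain \cite{Pa09}; see \cite{GPSU16} for the latter problem in negative curvature in any dimension. The closest results to ours are due to Ceki\'c and Lefeuvre. They proved that $A\mapsto W_A$ is \emph{locally} injective, modulo gauge, near a generic connection when $n\geq3$ \cite{CL1,CL2}. They also obtained global uniqueness in special classes, such as flat connections and sums of line bundles \cite{CL1}, and in negative curvature when the rank is small compared with the dimension \cite{CL3}. Theorem \ref{main} is global and restricts neither the rank nor the curvature.

Injectivity is known to fail on surfaces \cite{Pa09} and in dimensions divisible by four \cite{CL1}. The question whether it holds for all connections when $n$ is odd was left open in \cite{CL1,CL3}. Our next theorem shows that it fails on every manifold of dimension at least three.

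Let $\nabla^0$ be the sum of the Levi-Civita connection and the trivial connection on $T_\C M\oplus\C$. For $\phi\in C^\infty(M,\C)$ define a unitary connection on this bundle by
\begin{equation}\label{example}
\nabla^\phi_v=\nabla^0_v+\begin{pmatrix}0&\phi\,v\\-\bar\phi\,v^T&0\end{pmatrix},\qquad v\in TM,
\end{equation}
where $v^T=g(v,\cdot)$ is extended complex linearly. For real constant $\phi\neq0$ this is the classical Cartan connection that describes rolling on a sphere.

\begin{thm}\label{counter}
Let $(M,g)$ be any connected Riemannian manifold of dimension $n\geq3$, and suppose that $d\phi\wedge d\bar\phi\not\equiv0$. Then $\nabla^\phi$ and $\nabla^{\bar\phi}$ have conjugate holonomies along every closed geodesic, but they are not equivalent. They can be chosen irreducible, arbitrarily $C^\infty$-close to $\nabla^0$, and equal to $\nabla^0$ outside a given ball.
\end{thm}

In particular even local injectivity fails at $\nabla^0$, and the genericity assumption in Theorem \ref{main} cannot be removed.

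Wilson loops also appear in the wave trace of the connection Laplacian $\Delta_A=(\nabla^A)^*\nabla^A$. Note that $A$ and its complex conjugate $\bar A$, a connection on $\bar E$, are always isospectral. We say that the length spectrum is \emph{simple} if distinct unoriented closed geodesics, iterates included, have distinct lengths.

\begin{cor}\label{spectral}
Let $(M,g)$ be an Anosov manifold of dimension $n\geq3$ with simple length spectrum, and let $E$ be a Hermitian bundle. There is a residual set of unitary connections $A$ on $E$ with the following property. If $B$ is a unitary connection on any Hermitian bundle and $\Delta_B$ has the same eigenvalues as $\Delta_A$, with multiplicities, then $B$ is equivalent to $A$ or to $\bar A$.
\end{cor}

The proof of Theorem \ref{main} builds on the method used by Zhou \cite{Zh17} for connections on simple manifolds with boundary. There a pseudolinearization identity, going back to \cite{SU98,PSU12}, expresses the difference of two sets of data as an attenuated ray transform. Its normal operator is elliptic on solenoidal fields, which gives an estimate with a compact error. In \cite{Zh17} the error is removed for real-analytic coefficients, and uniqueness follows for generic \emph{pairs} of connections. That step has no counterpart here, since the examples in Theorem \ref{counter} can be real-analytic. Instead we apply the identity to two pairs of connections, and we use ellipticity in both unknowns together.

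To explain this, let $\pi:SM\to M$ be the unit sphere bundle and $X$ the geodesic vector field. Connections $A$ on $E$ and $B$ on $E'$ define a derivative along $X$ on sections of $\pi^*\Hom(E,E')$, given locally by
\[
\X_{A,B}\,u=Xu+B(v)u-uA(v).
\]
By a \emph{triple} we mean $\tau=(A,B,p)$, where $A\in\A$, $B$ is a unitary connection on $E'$, and $p(x,v):E_x\to E'_x$ is a smooth family of unitary isomorphisms with $\X_{A,B}\,p=0$. If $W_A=W_B$ then such a $p$ exists, by Theorem \ref{livsic} below. We call $\tau$ \emph{basic} if
\[
p(x,v)\,\sigma\,p(x,v)^{-1}\ \text{ is independent of }v\in S_xM
\]
for all $x\in M$ and $\sigma\in(\ad P)_x$. We will see that the two connections in a basic triple are equivalent.

Let $\tau_1,\tau_2$ be triples with the same bundle $E'$, and put $a=A_2-A_1$, $b=B_2-B_1$, $u=p_2-p_1$. We view $1$-forms as functions on $SM$. Since $\X_{A_2,B_2}p_2=\X_{A_1,B_1}u+bp_2-p_2a$, we have the pseudolinearization identity
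\begin{equation}\label{pseudo}
L_{\tau_1}(a,b,u)=ua-bu,\quad\text{where}\quad L_\tau(a,b,u):=\X_{A,B}\,u+bp-pa.
\end{equation}

In the next statement $\|\cdot\|_s$ is the $H^s$ norm, $\delta_{B_*}$ is the covariant divergence of a connection $B_*$, and $\Lambda_d(b,u)\in\C^{2d}$ lists the first $d$ Fourier coefficients of $b$ and of $u$; see Section \ref{prelim}. We write $c\cdot h=\sum c_jh_j$.

\begin{thm}\label{linear}
Let $\tau$ be a triple that is not basic, and let $B_*$ be a unitary connection on $E'$. There is an integer $d$ with the following property. For every $J\geq1$ there are $h_1,\dots,h_J\in\Omega^1(\ad P)$, an integer $K\geq n$ and a constant $C$ such that
\begin{equation}\label{linest}
|c|+\|b\|_{-K}+\|u\|_{-K}\leq C\big(\|L_\tau(c\cdot h,b,u)\|_K+|\Lambda_d(b,u)|\big)
\end{equation}
for all $c\in\R^J$, all smooth $u$, and all $b\in\Omega^1(\End E')$ with $\delta_{B_*}b=0$.
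\end{thm}

The essential point is that $d$ does not depend on $J$. Thus $A$ can move in arbitrarily many directions, while $B$ and $p$ can follow it in only boundedly many of them. Theorem \ref{main} will follow by counting dimensions.

\begin{rem}
The assumption $n\geq3$ is necessary. On an oriented Anosov surface, $TM$ is a complex line bundle of nonzero degree with trivial holonomy along all closed geodesics \cite{Pa09}. Tensoring with it shows that no connection is rigid.
\end{rem}

\begin{rem}
We do not classify the connections that are not rigid, and we do not claim that they form a nowhere dense set.
\end{rem}

Section \ref{prelim} collects the results that we quote. Theorem \ref{linear} is proved in Section \ref{stab} and Theorem \ref{counter} in Section \ref{noninj}. Section \ref{nonlin} contains the proof of Theorem \ref{main}, and Section \ref{spec} that of Corollary \ref{spectral}. Appendix \ref{gauge} provides the gauge fixing used in Section \ref{nonlin}.

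\section{Preliminaries}\label{prelim}

On each vector bundle over $M$ or $SM$ that occurs below we fix, once and for all, a positive self-adjoint Laplace type operator and an orthonormal basis of eigensections, ordered by eigenvalue. They define the norms $\|\cdot\|_s$, $s\in\R$, and the Fourier coefficients in $\Lambda_d$. These choices do not depend on any triple. We have
\begin{equation}\label{interp}
\|z\|_K^2\leq\|z\|_{-K}\|z\|_{3K}.
\end{equation}
Given $s,s'\in\R$ and $\epsilon>0$, there are $d$ and $C$ such that
\begin{equation}\label{compact}
\|b\|_{s-1}+\|u\|_{s'-1}\leq\epsilon\big(\|b\|_s+\|u\|_{s'}\big)+C|\Lambda_d(b,u)|.
\end{equation}
Since $\dim SM=2n-1$, multiplication is continuous on $H^K(SM)$ for $K\geq n$. For a unitary connection $B$ on $E'$ we write $d_B$ for the covariant derivative on $\End E'$ and $\delta_B$ for its formal adjoint. The principal symbol of $\delta_B$ is $b\mapsto-ib(\xi^\sharp)$.

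We use two theorems on closed geodesics. The first is the non-abelian Liv\v sic theorem of Ceki\'c and Lefeuvre, applied to the geodesic flow. The second is due to Dairbekov and Sharafutdinov.

\begin{thm}[\cite{CL1}]\label{livsic}
Let $A$ and $B$ be unitary connections on Hermitian bundles $E$ and $E'$ over an Anosov manifold. If $W_A=W_B$, there is a smooth unitary isomorphism $p:\pi^*E\to\pi^*E'$ with $\X_{A,B}\,p=0$.
\end{thm}

\begin{thm}[\cite{DS03}]\label{oneform}
On an Anosov manifold, a smooth $1$-form whose integral over every closed geodesic vanishes is exact.
\end{thm}

Let $\varphi_t$ be the geodesic flow and $\Phi_t$ its lift to $T^*SM$. Let $E_s,E_u$ be the stable and unstable bundles, and let $\Sigma\subset T^*SM$ be the union of the annihilators of $\R X\oplus E_s$ and $\R X\oplus E_u$. Let $V=\ker d\pi$, with annihilator $V^\perp$. By Klingenberg's theorem \cite{Kl74}, $M$ has no conjugate points and $V$ is transverse to $\R X\oplus E_s$ and to $\R X\oplus E_u$. In terms of covectors,
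\begin{equation}\label{geom}
\begin{gathered}
\Sigma\cap V^\perp=0,\\
\zeta\in V^\perp,\quad\Phi_t\zeta\in V^\perp,\quad\zeta(X)=0,\quad t\neq0\quad\Longrightarrow\quad\zeta=0.
\end{gathered}
\end{equation}

Now let $\mathcal E\to SM$ be a Hermitian bundle with a unitary connection, and let $\X$ be the covariant derivative along $X$. We need the following facts about Pollicott--Ruelle resolvents; see \cite{DZ16,DG16}, and \cite{CL1} for the unitary setting. The operators
\[
R_\pm(z)=\int_0^\infty e^{-zt}e^{\mp t\X}\,dt,\qquad\operatorname{Re}z>0,
\]
continue meromorphically to $\C$ as maps from smooth sections to distributional sections. Near $z=0$,
\[
R_\pm(z)=z^{-1}\Pi_0+R_\pm+O(z),
\]
where $\Pi_0$ is the $L^2$-orthogonal projection onto the finite dimensional space of smooth sections annihilated by $\X$. The wave front sets of the kernels satisfy
\begin{equation}\label{wf}
\WF'(R_\pm)\subset\{(\zeta,\zeta)\}\cup\{(\Phi_{\pm t}\zeta,\zeta):t\geq0,\ \zeta(X)=0\}\cup(\Sigma\times\Sigma).
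\end{equation}

Following Guillarmou \cite{Gu17}, put $\Pi=R_++R_-$. On a closed manifold this operator replaces $I^*I$, where $I$ is the attenuated ray transform. Expanding $R_\pm(z)(z\pm\X)u=u$ at $z=0$ gives, for smooth $u$,
\begin{equation}\label{resolvent}
u=R_+\X u+\Pi_0u,\qquad\Pi\X u=0.
\end{equation}

\section{Stability estimates}\label{stab}

In this section we fix $\tau=(A,B,p)$ and $B_*$ as in Theorem \ref{linear}. We take $\mathcal E=\pi^*\Hom(E,E')$ and $\X=\X_{A,B}$. Constants may depend on $\tau$ and $B_*$.

\subsection{Ellipticity of the normal operator}

Let $F\to M$ be a Hermitian bundle and $Q:\pi^*F\to\mathcal E$ a smooth bundle map. With $\pi_*$ denoting integration over the fibres, define
\[
N_Q=\pi_*Q^*\,\Pi\,Q\pi^*.
\]
The following lemma is proved in \cite{Gu17,CL1} for the weights that come from symmetric tensors. The same proof works for a general weight, and we include it.

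\begin{lemma}\label{psido}
The operator $\pi_*Q^*\Pi$ maps $C^\infty(SM,\mathcal E)$ continuously to $C^\infty(M,F)$. The operator $N_Q$ is a classical $\Psi$DO of order $-1$ with principal symbol
\begin{equation}\label{symbol}
\sigma(N_Q)(x,\xi)=2\pi\int_{S_xM}Q(x,v)^*Q(x,v)\,\delta(\xi(v))\,dv.
\end{equation}
\end{lemma}

\begin{proof}
If $f$ is smooth, then $\WF(Q^*\Pi f)\subset\Sigma$ by \eqref{wf}. This set does not meet $V^\perp\setminus0$, so the push-forward by $\pi$ is smooth. Continuity follows from the closed graph theorem.

Choose an even function $\chi\in C_c^\infty(\R)$, equal to $1$ near $0$, and supported where $|t|$ is smaller than the injectivity radius. Integration by parts gives
\[
R_\pm(z)=\int_0^\infty\chi(t)e^{-zt}e^{\mp t\X}\,dt-\int_0^\infty\chi'(t)e^{-zt}e^{\mp t\X}\,dt\;R_\pm(z).
\]
Taking constant terms at $z=0$, we obtain, for some number $\kappa$,
\[
\Pi=\int_\R\chi(t)e^{-t\X}\,dt-\sum_\pm\int_0^\infty\chi'(t)e^{\mp t\X}\,dt\;R_\pm+\kappa\Pi_0.
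\]
The last term is smoothing. The operator $\int_0^\infty\chi'(t)e^{\mp t\X}dt$ has wave front relation in $\{(\Phi_{\pm t}\zeta,\zeta):t\in\supp\chi',\ t>0,\ \zeta(X)=0\}$. By \eqref{wf}, the wave front relation of the middle term is therefore contained in
\[
\{(\Phi_t\zeta,\zeta):t\neq0,\ \zeta(X)=0\}\cup(\Sigma\times\Sigma).
\]
Multiplication by $Q$ and $Q^*$ does not enlarge this set. By \eqref{geom} it contains no nonzero element of $V^\perp\times V^\perp$. Hence the middle term contributes a smooth kernel to $N_Q$.

The first term contributes an operator of the form
\[
y\longmapsto\int_{S_xM}\int_\R\chi(t)\,\omega(x,v,t)\,y(\exp_x(-tv))\,dt\,dv,
\]
where $\omega$ is smooth and $\omega(x,v,0)=Q(x,v)^*Q(x,v)$. This is the local normal operator of a weighted ray transform. It is a classical $\Psi$DO of order $-1$ with symbol \eqref{symbol}; see \cite{FSU08} and \cite[Lemma 3.1]{Zh17}.
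\end{proof}

We now choose the weight. For $\alpha\in\Omega^1(\ad P)$, let $F=\C\oplus(T^*M\otimes\End E')$ and
\[
Q(x,v)(y,b)=b(v)\,p(x,v)-y\,p(x,v)\,\alpha(v).
\]
For a function $y$ and a $1$-form $b$ we then have
\begin{equation}\label{LQ}
L_\tau(y\alpha,b,u)=\X u+Q\pi^*(y,b).
\end{equation}
Let $\Gamma\subset T^*M\setminus0$ be the set of points at which the principal symbols of $N_Q$ and of $(y,b)\mapsto\delta_{B_*}b$ have no common nonzero null vector. It is open, conic and invariant under $\xi\mapsto-\xi$.

\begin{lemma}\label{elliptic}
(1) At any $(x,\xi)\in T^*M\setminus0$, a common null vector $(y,b)$ with $y=0$ is zero.\\
(2) One can choose $\alpha$ so that $\Gamma\neq\emptyset$.
\end{lemma}

\begin{proof}
By \eqref{symbol}, $(y,b)$ is a common null vector at $(x,\xi)$ if and only if $b(\xi^\sharp)=0$ and
\begin{equation}\label{null}
b(v)=y\,p(x,v)\,\alpha(v)\,p(x,v)^{-1}\quad\text{for all }v\in S_xM\text{ with }\xi(v)=0.
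\end{equation}
If $y=0$, then $b$ vanishes on $\ker\xi$ and on $\xi^\sharp$. This proves (1).

Since $\tau$ is not basic, there are $x_0$ and $\sigma\in(\ad P)_{x_0}$ for which
\[
f(v)=p(x_0,v)\,\sigma\,p(x_0,v)^{-1}
\]
is not constant on $S_{x_0}M$. Then $f$ is not constant on some great circle $v(t)=e_1\cos t+e_2\sin t$.

The functions $f(v(t))\cos t$ and $f(v(t))\sin t$ cannot both be linear in $v(t)$. Otherwise both $e^{it}f$ and $e^{-it}f$ would have only the Fourier modes $\pm1$. The modes of $f$ would then lie in $\{0,-2\}\cap\{0,2\}$, and $f$ would be constant on the circle. So there is a real covector $\eta$ such that $\eta(v)f(v)$ is not linear on the circle.

Choose $\alpha$ with $\alpha(x_0)=\eta\otimes\sigma$. As $n\geq3$, some $\xi_0\neq0$ annihilates $e_1$ and $e_2$. At $(x_0,\xi_0)$, equation \eqref{null} says that $y\,\eta(v)f(v)=b(v)$ on the circle, which forces $y=0$. By (1), $(x_0,\xi_0)\in\Gamma$.
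\end{proof}

\subsection{Stability up to an error}

Fix $\alpha$ and $(x_0,\xi_0)\in\Gamma$ as in the lemma. Choose coordinates near $x_0$ with $\xi_0=dx^1$, and a small coordinate ball $O\ni x_0$ with $\overline O\times\{\pm dx^1\}\subset\Gamma$. Let $Z$ be a scalar $\Psi$DO of order $0$ that is elliptic on the complement of $\Gamma$ and satisfies
\begin{equation}\label{Z}
\WF(Z)\cap\big(\overline O\times\{\pm dx^1\}\big)=\emptyset.
\end{equation}
The kernel of $R_+$ is a distribution on a compact manifold. So we may fix an integer $s\geq1$ such that $R_+:H^s\to H^{-s}$ is bounded.

\begin{lemma}\label{error}
There are $K\geq\max(s,n)$ and $C_0$ such that, for all smooth $y,b,u$ with $\delta_{B_*}b=0$,
\begin{multline*}
\|y\|_s+\|b\|_s+\|u\|_{-s}\leq C_0\big(\|L_\tau(y\alpha,b,u)\|_K+\|Zy\|_s\\
+\|y\|_{s-1}+\|b\|_{s-1}+\|u\|_{-s-1}\big).
\end{multline*}
\end{lemma}

\begin{proof}
Consider the system $(y,b)\mapsto(N_Q(y,b),\delta_{B_*}b,Zy)$. Its principal symbol is injective on $\Gamma$ by definition. Outside $\Gamma$ the last row forces $y=0$, and Lemma \ref{elliptic}(1) gives injectivity again. After reducing the three rows to order zero, a left parametrix yields
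\begin{equation}\label{e1}
\|y\|_s+\|b\|_s\lesssim\|N_Q(y,b)\|_{s+1}+\|Zy\|_s+\|y\|_{s-1}+\|b\|_{s-1}.
\end{equation}

Put $f=L_\tau(y\alpha,b,u)$. By \eqref{LQ} and \eqref{resolvent}, $N_Q(y,b)=\pi_*Q^*\Pi f$. Lemma \ref{psido} gives, for some $K\geq\max(s,n)$,
\begin{equation}\label{e2}
\|N_Q(y,b)\|_{s+1}\lesssim\|f\|_K.
\end{equation}
Finally $u=R_+(f-Q\pi^*(y,b))+\Pi_0u$, and $\Pi_0$ is smoothing. Hence
\begin{equation}\label{e3}
\|u\|_{-s}\lesssim\|f\|_s+\|y\|_s+\|b\|_s+\|u\|_{-s-1}.
\end{equation}
The lemma follows from \eqref{e1}, \eqref{e2} and \eqref{e3}.
\end{proof}

\subsection{Stability up to finitely many parameters}

\begin{proof}[Proof of Theorem \ref{linear}]
By \eqref{compact} we can choose $d$ so that
\[
C_0\big(\|b\|_{s-1}+\|u\|_{-s-1}\big)\leq\tfrac12\big(\|b\|_s+\|u\|_{-s}\big)+C|\Lambda_d(b,u)|.
\]
This choice is made before $J$ is given.

Fix a real function $\psi\in C_c^\infty(O)$, not identically zero. Given $J$, put
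\[
y_j=\psi(x)\cos(j\lambda x^1),\quad j=1,\dots,J,\qquad y=\sum_jc_jy_j,
\]
where $\lambda$ is large. By the Riemann--Lebesgue lemma, in the coordinate $L^2$ norm,
\[
\|\partial_1^sy\|_{L^2}^2=\lambda^{2s}\Big(\tfrac12\|\psi\|_{L^2}^2\sum_jj^{2s}c_j^2+o(1)|c|^2\Big),\qquad\lambda\to\infty.
\]
Thus $\|y\|_s\gtrsim\lambda^s|c|$ for large $\lambda$. On the other hand $\|y\|_{s-1}\lesssim\lambda^{s-1}|c|$, and $\|Zy\|_s=O(\lambda^{-\infty})|c|$ by \eqref{Z}. So we can fix $\lambda$ such that, for all $c\in\R^J$,
\[
C_0\big(\|Zy\|_s+\|y\|_{s-1}\big)\leq\tfrac12\|y\|_s,\qquad|c|\leq\|y\|_s.
\]
Every error term in Lemma \ref{error} except $|\Lambda_d(b,u)|$ can now be absorbed by the left-hand side. This gives \eqref{linest} with $h_j=y_j\alpha$.
\end{proof}

\begin{rem}\label{dense}
Replacing each $h_j$ by a form within $\epsilon$ of it in $H^K$ changes $\|L_\tau(c\cdot h,b,u)\|_K$ by $O(\epsilon|c|)$. For small $\epsilon$, \eqref{linest} survives with $2C$ in place of $C$. The $h_j$ may therefore be taken from any fixed countable dense subset of $\Omega^1(\ad P)$.
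\end{rem}

\section{Non-injectivity}\label{noninj}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $e=(0,1)\in T_\C M\oplus\C$ and $v\in S_xM$. The fibre at $x$ is the orthogonal sum of the complex plane spanned by $v,e$ and the complexification of $v^\perp$. The matrix in \eqref{example} vanishes on the second summand. On the first, in the basis $v,e$, it equals $\left(\begin{smallmatrix}0&\phi\\-\bar\phi&0\end{smallmatrix}\right)$.

Let $p(x,v)$ be $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on the first summand and the identity on the second. Then $p$ is unitary. It is $\nabla^0$-parallel along geodesics, because $v$ and $e$ are. Moreover
\[
\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}0&\phi\\-\bar\phi&0\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}^{-1}=\begin{pmatrix}0&\bar\phi\\-\phi&0\end{pmatrix}.
\]
Hence $p$ intertwines the parallel transports of $\nabla^\phi$ and $\nabla^{\bar\phi}$ along every geodesic. On a closed geodesic it conjugates the holonomies.

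To distinguish the two connections we compute the curvature $F^\phi$ of $\nabla^\phi$. Let $v_1,v_2\in T_xM$ be orthonormal and let $\mathcal R$ be the Riemann tensor. Since the Levi-Civita connection is metric and torsion free,
\begin{equation}\label{curv}
F^\phi(v_1,v_2)=\begin{pmatrix}S&w\\-w^*&0\end{pmatrix},\qquad
\begin{aligned}
S&=\mathcal R(v_1,v_2)-|\phi|^2(v_1v_2^T-v_2v_1^T),\\
w&=d\phi(v_1)\,v_2-d\phi(v_2)\,v_1.
\end{aligned}
\end{equation}
The matrix $S$ is real and skew-symmetric, so $\tr S^3=0$. Also $v_1^TSv_2=\sec(v_1,v_2)-|\phi|^2$, where $\sec$ is the sectional curvature. Therefore
\begin{equation}\label{cubic}
\tr F^\phi(v_1,v_2)^3=-3w^*Sw=3\big(\sec(v_1,v_2)-|\phi|^2\big)\,(d\phi\wedge d\bar\phi)(v_1,v_2).
\end{equation}
The left-hand side is gauge invariant, and the right-hand side changes sign when $\phi$ is replaced by $\bar\phi$. If the connections were equivalent, \eqref{cubic} would thus vanish identically.

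Suppose it does, and let $U$ be the nonempty open set where $d\phi\wedge d\bar\phi\neq0$. At $x\in U$ this $2$-form is nonzero on a dense set of planes, so all sectional curvatures at $x$ equal $|\phi(x)|^2$. As $n\geq3$, Schur's lemma shows that $|\phi|$ is locally constant on $U$. This is impossible, since $\phi:U\to\C$ is a submersion.

For the last assertion, choose $\phi_0$ supported in the given ball, equal to $1$ near some point $x$, and with $d\phi_0\wedge d\bar\phi_0\not\equiv0$. Put $\phi=t\phi_0$ with $t>0$. For all but finitely many $t$, the map $v_1\wedge v_2\mapsto S$ is an isomorphism $\Lambda^2T_xM\to\mathfrak{so}(T_xM)$, and the same holds at nearby points. There $w=0$.

A parallel endomorphism commutes with the curvature. Since $\mathfrak{so}(n)$ acts irreducibly on $\C^n$ for $n\geq3$, near $x$ it has the form $\operatorname{diag}(\mu_1\mathrm{id},\mu_2)$. The off-diagonal part of its covariant derivative vanishes only if $t(\mu_1-\mu_2)=0$. So every parallel endomorphism is scalar. This means that $\nabla^\phi$ is irreducible, and the same holds for $\nabla^{\bar\phi}$. Both tend to $\nabla^0$ as $t\to0$.
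\end{proof}

\begin{rem}
The two connections above are complex conjugates of each other, but this is inessential. Let $\beta$ be a real $1$-form with $d\beta\not\equiv0$. The same $p$ intertwines $\nabla^\phi+i\beta$ and $\nabla^{\bar\phi}+i\beta$ along geodesics. They are inequivalent, by \eqref{cubic} applied to the trace-free parts of their curvatures. Neither is equivalent to the conjugate of the other, because both curvatures have trace $(n+1)i\,d\beta$.
\end{rem}

\section{The non-linear problem}\label{nonlin}

We first treat basic triples.

\begin{lemma}\label{basic}
If $(A,B,p)$ is a basic triple, then $B$ is equivalent to $A$.
\end{lemma}

\begin{proof}
Write $E=\bigoplus E_j$ according to the irreducible summands of $\C^r$. They are pairwise inequivalent and $G$ is connected. So the unital complex algebra generated by $\ad P$ is, fibrewise, $\mathfrak E=\bigoplus\End E_j$. Hence $\iota(\sigma)=p\sigma p^{-1}$ is independent of $v$ for every $\sigma\in\mathfrak E$, and it defines a smooth algebra homomorphism $\iota:\mathfrak E\to\End E'$ over $M$. For a section $\sigma$ of $\mathfrak E$, differentiating $\iota(\sigma)p=p\sigma$ along $X$ gives
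\[
\nabla^B(\iota\sigma)=\iota(\nabla^A\sigma).
\]
Therefore the induced connection on $\Hom(E,E')$ preserves
\[
\mathcal L_j=\{T\in\Hom(E_j,E'):\ \iota(\sigma)T=T\sigma\text{ for all }\sigma\in\mathfrak E\}.
\]
By Schur's lemma $\mathcal L_j$ is a line bundle. Its fibre at $x$ is spanned by $p_j(x,v)=p(x,v)|_{E_j}$, for any $v\in S_xM$.

The spheres $S_xM$ are simply connected. So over a small ball in $M$ we can write $p_j(x,v)=e^{i\theta(x,v)}T(x)$, with $\theta$ smooth and real and $T$ a section of $\mathcal L_j$. Let $\theta_0(x)$ be the mean of $\theta$ over $S_xM$. Neither $\theta'=\theta-\theta_0$ nor $T'=e^{i\theta_0}T$ depends on the choices. Both are therefore globally defined, and $p_j=e^{i\theta'}T'$.

The section $T'$ has constant norm, so $\nabla T'=i\beta\otimes T'$ for a real $1$-form $\beta$. The equation $\X_{A,B}\,p_j=0$ becomes $X\theta'+\beta(v)=0$. Thus $\beta$ integrates to zero over every closed geodesic. By Theorem \ref{oneform}, $\beta=d\kappa$ for a real function $\kappa$. Then $T_j=e^{-i\kappa}T'$ is parallel, and at each point it is a unimodular multiple of $p_j$. The sum of the $T_j$ is a parallel unitary isomorphism $E\to E'$.
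\end{proof}

Next we arrange the remaining triples into countably many sets on which \eqref{linest} is uniform. This avoids any perturbation theory for the resolvents.

Up to isomorphism there are countably many Hermitian bundles $E'$ over $M$; fix one in each class. For each of them let $\mathcal B(E')$ be the countable set of connections given by Lemma \ref{coulomb}. Let $\mathcal T$ be the set of triples $(A,B,p)$ that are not basic, where $B$ is a connection on one of these bundles and
\begin{equation}\label{cg}
\delta_{B_*}(B-B_*)=0\quad\text{for some }B_*\in\mathcal B(E').
\end{equation}

Every $A\in\A$ that is not rigid is the first entry of a triple in $\mathcal T$. Indeed, take $B$ inequivalent to $A$ with $W_B=W_A$. By Lemma \ref{coulomb} we may assume \eqref{cg}. Theorem \ref{livsic} provides $p$, and by Lemma \ref{basic} the triple is not basic.

\begin{lemma}\label{pieces}
Fix $m\geq0$. Then $\mathcal T$ is a countable union of sets $\mathcal T_\nu$, each with the following property. There are integers $d,K$, a constant $C$, forms $h_1,\dots,h_J\in\Omega^1(\ad P)$ with $J=m+4d+1$, and a bounded map $\ell:\mathcal T_\nu\to\R^{4d}$ such that
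\begin{equation}\label{lip}
|c|\leq C\big(\|A_2-A_1-c\cdot h\|_K+|\ell(\tau_2)-\ell(\tau_1)|\big)
\end{equation}
for all $\tau_1,\tau_2\in\mathcal T_\nu$ and all $c\in\R^J$.
\end{lemma}

\begin{proof}
For $\tau\in\mathcal T$ choose $B_*$ as in \eqref{cg}. Take $d$ from Theorem \ref{linear}, and apply that theorem with $J=m+4d+1$. By Remark \ref{dense} we may choose the $h_j$ in a fixed countable set. We may also assume that $C$ is an integer and that $\|p\|_K\leq C$. The list
\[
(E',B_*,d,K,C,h_1,\dots,h_J)
\]
takes only countably many values. It is therefore enough to decompose the set of triples with one given list. Below, $C_1$ and $C_2$ depend only on that list.

Let $\tau_1,\tau_2$ be two such triples, and let $z=(a,b,u)$ be their difference as in \eqref{pseudo}. Then $\delta_{B_*}b=0$. Given $c$, put $a'=a-c\cdot h$. By \eqref{pseudo},
\[
L_{\tau_1}(c\cdot h,b,u)=p_1a'+ua-bu.
\]
Apply \eqref{linest} at $\tau_1$. Using the product estimate in $H^K$ and the inequality $\|a\|_{-K}\leq\|c\cdot h\|_{-K}+\|a'\|_{-K}$, we get
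\[
|c|+\|z\|_{-K}\leq C_1\big(\|a'\|_K+\|z\|_K^2+|\Lambda_d(b,u)|\big).
\]
We absorb the quadratic term by interpolation, as in \cite{SU09,GL19}. If $\|z\|_{3K}\leq1/(2C_1)$, then \eqref{interp} gives $C_1\|z\|_K^2\leq\frac12\|z\|_{-K}$. Hence
\[
|c|\leq C_2\big(\|a'\|_K+|\Lambda_d(b,u)|\big).
\]

Since $H^{3K}$ is separable, the triples with the given list are covered by countably many sets of $H^{3K}$-diameter at most $1/(2C_1)$. On each of them $\ell(\tau)=\Lambda_d(B-B_*,p)\in\C^{2d}=\R^{4d}$ is bounded, and $\Lambda_d(b,u)=\ell(\tau_2)-\ell(\tau_1)$. This proves \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is the case $m=0$ of part (2). Let $\mathcal W_\nu$ be the set of families $\mathcal F\in C^\infty([0,1]^m,\A)$ such that $\mathcal F(t)$ is the first entry of a triple in $\mathcal T_\nu$ for some $t$. Every family with a member that is not rigid lies in some $\mathcal W_\nu$. It suffices to prove that each $\mathcal W_\nu$ is nowhere dense.

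Suppose that $\overline{\mathcal W_\nu}$ contains a neighbourhood of $\mathcal F_0$, and use the notation of Lemma \ref{pieces}. There is a ball $D\subset\R^J$ about the origin such that $\mathcal F_0+c\cdot h\in\overline{\mathcal W_\nu}$ for all $c\in D$. For small $\epsilon>0$ choose an $\epsilon$-separated set $D_\epsilon\subset D$ with $\#D_\epsilon\gtrsim\epsilon^{-J}$. For each $c\in D_\epsilon$ we can find $t_c\in[0,1]^m$ and a triple $\tau_c\in\mathcal T_\nu$ whose first entry $A_c$ satisfies
\[
\|A_c-\mathcal F_0(t_c)-c\cdot h\|_K\leq\epsilon^2.
\]

The map $\mathcal F_0$ is Lipschitz into $H^K$. So for distinct $c,c'\in D_\epsilon$, \eqref{lip} gives
\[
\epsilon\leq|c'-c|\leq C'\big(\epsilon^2+|t_{c'}-t_c|+|\ell(\tau_{c'})-\ell(\tau_c)|\big),
\]
with $C'$ independent of $\epsilon$. For small $\epsilon$, the points $(t_c,\ell(\tau_c))$ are therefore separated by a fixed multiple of $\epsilon$. They lie in a fixed bounded subset of $\R^{m+4d}$, so $\#D_\epsilon\lesssim\epsilon^{-m-4d}$. Since $J=m+4d+1$, this is a contradiction as $\epsilon\to0$.
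\end{proof}

\section{The spectrum of the connection Laplacian}\label{spec}

We use the trace formula of Duistermaat and Guillemin \cite{DG75} in its version for bundles; see \cite{CL1,CL3}, where it is applied to this problem. Let $\lambda_j$ be the eigenvalues of $\Delta_A$. Let $\gamma$ be a primitive closed geodesic of length $T$ on an Anosov manifold, and suppose that $\gamma$ and its reverse $\gamma^{-1}$ are the only closed geodesics of that length. Then the leading singularity of $\sum_je^{-it\sqrt{\lambda_j}}$ at $t=T$ is
\[
\kappa_\gamma\,\big(W_A(\gamma)+W_A(\gamma^{-1})\big)\,(t-T-i0)^{-1},
\]
where $\kappa_\gamma\neq0$ depends only on $g$ and $\gamma$.

\begin{proof}[Proof of Corollary \ref{spectral}]
We have $W_A(\gamma^{-1})=\overline{W_A(\gamma)}=W_{\bar A}(\gamma)$. So if $\Delta_A$ and $\Delta_B$ are isospectral, the trace formula gives
\[
W_{A\oplus\bar A}=W_{B\oplus\bar B}.
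\]
The standard representation of $U(r)$ and its conjugate are irreducible and inequivalent. Hence Theorem \ref{main} applies to the group $\{\operatorname{diag}(k,\bar k):k\in U(r)\}\subset U(2r)$ and the unitary frame bundle of $E$. It shows that $A\oplus\bar A$ is rigid for a residual set of $A$.

We may also require $A$ to be irreducible. To see this, fix a point $x$ and independent vectors $e_1,e_2,e_3\in T_xM$. The condition that only scalars commute with both curvature endomorphisms $F_A(e_1,e_2)$ and $F_A(e_1,e_3)$ is open, and it implies irreducibility. It is dense, since these two matrices can be varied freely by perturbations of $A$ that vanish at $x$.

For such $A$, there is a parallel unitary isomorphism $E\oplus\bar E\to E'\oplus\bar E'$. In particular $E'$ has rank $r$, and there is a nonzero parallel map $T$ from $E$ to $E'$ or to $\bar E'$. By irreducibility $T^*T$ is a positive constant, so a multiple of $T$ is a parallel unitary isomorphism. Thus $B$ is equivalent to $A$ or to $\bar A$.
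\end{proof}

\appendix

\section{A countable family of Coulomb gauges}\label{gauge}

The following is a consequence of the usual slice construction; compare \cite[Proposition 2.3.4]{DK90}.

\begin{lemma}\label{coulomb}
Let $E'$ be a Hermitian bundle over $M$. There is a countable set $\mathcal B(E')$ of unitary connections such that every unitary connection on $E'$ is equivalent to a smooth connection $B'$ with $\delta_{B_*}(B'-B_*)=0$ for some $B_*\in\mathcal B(E')$.
\end{lemma}

\begin{proof}
Let $\mathcal B(E')$ be any countable $C^\infty$-dense set of unitary connections. Let $B$ be given, and fix an integer $k>n/2+1$. Denote by $Y^s$ the space of skew-Hermitian $H^s$ sections of $\End E'$ that are orthogonal to $\ker d_B$. For $\chi\in Y^{k+1}$ and a skew-Hermitian $1$-form $\beta$ of class $H^k$, put
\[
\Psi(\chi,\beta)=\delta_B\big(e^{-\chi}d_Be^\chi+e^{-\chi}\beta e^\chi\big)\in Y^{k-1}.
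\]
This map is smooth and $\Psi(0,0)=0$. Its derivative in $\chi$ at the origin is the isomorphism $\delta_Bd_B:Y^{k+1}\to Y^{k-1}$. By the implicit function theorem, $\Psi(\chi,\beta)=0$ has a solution $\chi$ whenever $\beta$ is small.

Take $\beta=B_*-B$ with $B_*\in\mathcal B(E')$ close to $B$, and put $q=e^\chi$. The equation expresses $\delta_Bd_Bq$ as a polynomial in $q$, $q^*$ and their first derivatives, with smooth coefficients. Elliptic regularity then shows that $q$ is smooth.

Let $\tilde B$ be the gauge transform of $B_*$ by $q$, and put $\omega=\tilde B-B$, so that $\delta_B\omega=0$. In an orthonormal frame,
\[
\delta_{\tilde B}\omega=\delta_B\omega-\sum_j[\omega(e_j),\omega(e_j)]=0.
\]
Thus $\delta_{\tilde B}(B-\tilde B)=0$. Transforming both connections by $q^{-1}$ gives the required $B'$.
\end{proof}

\end{document}
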